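\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\dif{{\mathrm d}}
\def\eps{\varepsilon}
\def\mE{{\mathbb E}}
\def\mP{{\mathbb P}}
\def\mR{{\mathbb R}}
\def\mL{{\mathbb L}}
\def\sF{{\mathscr F}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\1{{\mathbf 1}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\allowdisplaybreaks

\begin{document}

\title[SDEs with irregular drifts and stochastic volatility]{The sharp threshold for pathwise uniqueness of SDEs with irregular drifts and stochastic volatility}
\author{Claude}
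\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nondegenerate It\^o equations whose drift has spatial smoothness $\alpha\in[0,1)$ and whose diffusion coefficient is random, Lipschitz in space, and of regularity $\gamma\in(0,1/2]$ in time. We prove existence and pathwise uniqueness when $\alpha+2\gamma\geq1$, and give counterexamples whenever $\alpha+2\gamma<1$. No Malliavin differentiability is assumed. In particular, the theorems of Veretennikov and of Krylov and R\"ockner remain true with semimartingale volatility. As an application, Euler's scheme converges strongly for bounded drifts.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{SDEs with random diffusion coefficients}
Let $(\Omega,\sF,\mP;(\sF_t)_{t\in[0,1]})$ satisfy the usual conditions and carry a $d$-dimensional $\sF_t$-Brownian motion $W$. We study the equation
\begin{align}\label{SDE}
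\dif X_t=\big[b_t(X_t)+\beta_t(X_t)\big]\dif t+\sigma_t(X_t)\dif W_t,\quad X_0=\xi,\quad t\in[0,1].
\end{align}
Here $\xi$ is $\sF_0$-measurable, $b$ is a deterministic irregular vector field, and $\beta_t(\omega,x)\in\mR^d$ and $\sigma_t(\omega,x)\in\mR^d\otimes\mR^d$ are progressively measurable random fields. A \emph{solution} is a continuous adapted process which satisfies \eqref{SDE} and $\int_0^1|b_t(X_t)|^2\dif t<\infty$ a.s.

Suppose that $\sigma$ is deterministic, Lipschitz and nondegenerate, and that $\beta=0$. Then \eqref{SDE} is strongly well posed for bounded measurable $b$, by the work of Zvonkin \cite{Zv} and Veretennikov \cite{Ve}. By Krylov and R\"ockner \cite{KR} and Zhang \cite{Zh11}, the same holds for $b\in\mL^q_p:=L^q(\mR;L^p(\mR^d))$ with
\begin{align}\label{pq}
p,q\in(2,\infty),\qquad \frac dp+\frac2q<1.
\end{align}
These proofs remove the drift with the solution of a backward parabolic equation. When the coefficients are random, this solution is not adapted. For random drifts the difficulty was pointed out in \cite{FGP}; see also \cite{DR,MT}. For random $\sigma$, the best general result that we know is due to Zhao \cite[Theorem 1.1]{Zhao}. He works on the Wiener filtration and assumes that $b$ is H\"older continuous in $x$, and that the Malliavin derivatives $D_s\sigma_t(x)$ are H\"older continuous in $x$ with values in $L^r(\Omega)$ for a large $r$, uniformly in $s\leq t$. This leaves open the following question:
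\begin{quote}
\emph{How regular must a random diffusion coefficient be for the noise to regularize a drift of given smoothness? In particular, when does Veretennikov's theorem survive?}
\end{quote}

To answer it we make the following assumptions. Below $a:=\sigma\sigma^*$, the constant $\kappa\geq1$ is fixed, and functions defined for $t\in[0,1]$ are extended by zero.

\begin{enumerate}
\item[{\bf (H)}] For all $t,\omega,x,y$, we have $|\beta_t(x)|\leq\kappa$, $\kappa^{-1}I\leq a_t(x)\leq\kappa I$ and
$$
|\beta_t(x)-\beta_t(y)|+|\sigma_t(x)-\sigma_t(y)|\leq\kappa|x-y|.
$$
\item[{\bf (H$^\sigma_\gamma$)}] There is a field of symmetric matrices $\hat a_{s,t}(\omega,x)$, $0\leq s\leq t\leq1$, which is $\kappa$-Lipschitz in $x$ and satisfies $\kappa^{-1}I\leq\hat a\leq\kappa I$. For each $v$, its restriction to $\{s\leq v\}$ is jointly measurable, Borel in $(s,t,x)$ and $\sF_v$-measurable in $\omega$. Moreover, for all $s\leq t$ and every $\sF_s$-measurable random vector $\zeta$,
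\begin{align}\label{Fore}
\mE|a_t(\zeta)-\hat a_{s,t}(\zeta)|^{1/\gamma}\leq\kappa(t-s).
\end{align}
\item[{\bf (H$^b_\alpha$)}] For some $p,q$ as in \eqref{pq}, we have $b\in\mL^q_p+L^\infty$ and $\|\chi b\|_{(\alpha)}<\infty$ for every $\chi\in C_c^\infty(\mR^d)$, where
$$
\|f\|_{(\alpha)}:=\|f\|_{\mL^q_p}+\sup_{y\neq0}|y|^{-\alpha}\|f(\cdot,\cdot+y)-f\|_{\mL^q_p}.
$$
\end{enumerate}
Condition {\bf (H$^\sigma_\gamma$)} says that $a_t$ can be predicted at time $s$ with an error of order $(t-s)^\gamma$. Condition {\bf (H$^b_0$)} only says that $b\in\mL^q_p+L^\infty$. Every $b\in L^\infty([0,1];C^\alpha_b(\mR^d))$ satisfies {\bf (H$^b_\alpha$)}.

\begin{theorem}\label{Th1}
Let $\alpha\in[0,1)$ and $\gamma\in(0,1/2]$ satisfy
\begin{align}\label{Thr}
\alpha+2\gamma\geq1.
\end{align}
Under {\bf (H)}, {\bf (H$^\sigma_\gamma$)} and {\bf (H$^b_\alpha$)}, equation \eqref{SDE} has a solution for every $\sF_0$-measurable $\xi$, and any two solutions are indistinguishable.
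\end{theorem}

Here are the main examples. Let $\sigma_t(x)=\bar\sigma(t,V_t,x)$, where $\bar\sigma$ is bounded, uniformly nondegenerate, Borel in $t$ and Lipschitz in the other variables, and $V$ is progressively measurable with $\mE|V_t-V_s|^{1/\gamma}\leq C|t-s|$. Then {\bf (H$^\sigma_\gamma$)} holds with $\hat a_{s,t}(x)=(\bar\sigma\bar\sigma^*)(t,V_s,x)$. The dependence between $V$ and $W$ is arbitrary.
\begin{enumerate}[(i)]
\item Let $V$ be an It\^o semimartingale with bounded drift, bounded diffusion coefficient and bounded second moment of the jump kernel. Then $\gamma=1/2$, and all drifts in $\mL^q_p+L^\infty$ are allowed.
\item Let $V_t=\int_0^t(t-s)^{H-1/2}\dif W_s$ with $H\in(0,1/2)$, as in rough volatility models. Then $\gamma=H$, and all bounded $(1-2H)$-H\"older drifts are allowed.
\item In (ii), a bounded drift $b(x)$ of locally bounded variation is allowed as soon as $2H>1-1/(d\vee2)$, because it satisfies {\bf (H$^b_\alpha$)} with $\alpha=1/p$.
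\end{enumerate}
Malliavin bounds also lead to $\gamma=1/2$. Indeed, on the Wiener space, if $\mE\sup_x|D_sa_t(x)|^2$ is bounded in $s\leq t$, then the Clark--Ocone formula gives \eqref{Fore} with $\hat a_{s,t}=\mE(a_t|\sF_s)$. We stress that the irregular part of our drift is deterministic, whereas \cite{Zhao} also treats random H\"older drifts.

\subsection{Sharpness of the threshold}
Condition \eqref{Thr} cannot be weakened, even in dimension one and for a volatility that does not depend on $x$.

\begin{theorem}\label{Th2}
Let $\alpha,\gamma>0$ and $\alpha+2\gamma<1$. There exist $b\in L^\infty([0,1];C_b^\alpha(\mR))$, a filtered probability space with a Brownian motion $W$, and a continuous adapted process $\sigma_t\in[1/2,2]$ such that
$$
\|\sigma_t-\sigma_s\|_{L^m(\Omega)}\leq C_m|t-s|^\gamma\quad\text{for all }m<\infty,
$$
and the equation $\dif X_t=b_t(X_t)\dif t+\sigma_t\dif W_t$, $X_0=0$, has two solutions which differ with probability at least $1/2$.
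\end{theorem}

Adding independent Brownian coordinates gives an example in every dimension. In particular, $\gamma=1/2$ is exactly the regularity needed for Veretennikov's theorem. For obstructions of a different kind, with constant $\sigma$, see \cite{HR}.

The threshold has a simple explanation. A mode of $b$ with frequency $\lambda$ has Lipschitz constant $\lambda^{1-\alpha}$, and the noise averages it over times of order $\lambda^{-2}$. Over such times the unpredictable part of $a$ has size $\lambda^{-2\gamma}$. Its resonance with the mode leaves an averaged drift with Lipschitz constant $\lambda^{1-\alpha-2\gamma}$. On the critical line all dyadic frequencies contribute equally, and a logarithm is lost.

To prove Theorem \ref{Th1} we replace Zvonkin's map by the flow of an ODE. Its vector field is the drift smoothed by a Gaussian kernel whose covariance is predicted from the past. This map is adapted, and it removes the drift up to a log-Lipschitz remainder. Several ingredients are known. Freezing a random coefficient to produce a Gaussian step appears in \cite{FP}. Regularity is measured through predictions from the past in \cite{Ge}, and flows of mollified drifts are used for heat kernel bounds in \cite{MPZ}. Logarithmic losses are absorbed by Osgood type arguments in \cite{Da,ABLM}. Lemma \ref{LeSq} below is a variant of Krylov's parabolic Littlewood--Paley inequality \cite{Kr}.

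\subsection{Euler's scheme}
For $h=1/N$ and $t_h:=[t/h]h$, define
\begin{align}\label{Euler}
\dif X^h_t=\big[b_t(X^h_{t_h})+\beta_{t_h}(X^h_{t_h})\big]\dif t+\sigma_{t_h}(X^h_{t_h})\dif W_t,\quad X^h_0=\xi.
\end{align}

\begin{theorem}\label{Th3}
In addition to the assumptions of Theorem \ref{Th1}, suppose that $b$ is bounded and that $t\mapsto(\beta_t(x),\sigma_t(x))$ is continuous in probability for each $x$. Then for every $m\in[1,\infty)$,
$$
\lim_{h\to0}\mE\Big(\sup_{t\in[0,1]}|X^h_t-X_t|^m\Big)=0.
$$
\end{theorem}

For deterministic coefficients, convergence with a measurable drift goes back to Gy\"ongy and Krylov \cite{GK}, and rates are given in \cite{DGL}. We do not obtain a rate. To control the drift at the grid points we use the discretized Krylov estimate of Zhang \cite{Zh19}, which allows random coefficients.

\subsection{Plan and notations}
Section 2 contains Krylov's estimate for \eqref{SDE} and a square function bound. Theorems \ref{Th1}, \ref{Th2} and \ref{Th3} are proved in Sections 3, 4 and 5. We use the following conventions.
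\begin{itemize}
\item $\|f\|:=\|f\|_{\mL^q_p}$ and $Z^*_t:=\sup_{s\leq t}|Z_s|$. For a matrix $A$, $D^2F:A:=\sum_{ij}A_{ij}\partial_{ij}F$.
\item $\varphi_\Sigma$ is the centered Gaussian density with covariance $\Sigma$, and $P_tf:=\varphi_{tI}*f$. We write $\cS_\tau$ for the convex set of symmetric matrices with $\kappa^{-1}\tau I\leq\Sigma\leq\kappa\tau I$.
\item We fix $\nu\in(2,p\wedge q)$ with $\nu(d/p+2/q)<2$, and define $\mu>1$ by $1/\mu=1/\nu+1/2$.
\item $A\lesssim B$ means $A\leq CB$. Unless stated otherwise, $C$ depends only on $d,p,q,\nu,\alpha,\gamma,\kappa$.
\end{itemize}

\section{Krylov's estimate and a square function}

In this section and the next, the assumptions of Theorem \ref{Th1} are in force. For a continuous adapted process $U$, put $\hat a^U_{s,w}:=\hat a_{s\vee0,w}(U_{s\vee0})$. For $0\leq v<r\leq1$ and $\tau:=r-v$, define
\begin{align}\label{Sigma}
\Sigma^U(v,r):=\frac1\tau\int_{v-\tau}^v\int_v^r\hat a^U_{s,w}\,\dif w\,\dif s\in\cS_\tau,\qquad\Sigma^U(r,r):=0.
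\end{align}
This is an $\sF_v$-measurable prediction of $\int_v^ra_w(U_w)\dif w$. The average in $s$ makes it Lipschitz in $v$.

\begin{lemma}\label{LeCov}
The map $v\mapsto\Sigma^U(v,r)$ is Lipschitz, and for a.e. $v$,
$$
\partial_v\Sigma^U(v,r)=e^U(v,r)-a_v(U_v),
$$
where $e^U$ is progressively measurable in $v$ and $|e^U|\lesssim1$. For two processes $X,Y$,
\begin{align}\label{CovLip}
\tau^{-1}|\Sigma^X(v,r)-\Sigma^Y(v,r)|+|e^X(v,r)-e^Y(v,r)|\lesssim(X-Y)^*_v.
\end{align}
If $\dif U=B\dif t+\varsigma\dif W$ with $|\varsigma|\leq K$, and $\rho\leq1$ is a stopping time, then
\begin{align}\label{CovErr}
\mE\big(\1_{v\leq\rho}|e^U(v,r)|^{1/\gamma}\big)\leq C_K\tau\Big(1+\mE\int_0^\rho|B_t|^2\dif t\Big).
\end{align}
\end{lemma}

\begin{proof}
As a function of $v$, the indicator of the domain of integration in \eqref{Sigma} is $\1\{s<v<w\wedge\frac{s+r}2\}$, where $w<r$. By Fubini's theorem the double integral is absolutely continuous in $v$. Differentiating gives the stated formula with
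\begin{align*}
e^U(v,r):={}&a_v(U_v)-\frac1\tau\int_{v-\tau}^v\hat a^U_{s,v}\dif s+\frac1{\tau^2}\int_{v-\tau}^v\int_v^r\hat a^U_{s,w}\dif w\dif s\\
&+\frac1\tau\int_v^r\big(\hat a^U_{v,w}-2\hat a^U_{v-\tau,w}\big)\dif w.
\end{align*}
The boundedness of $e^U$ and \eqref{CovLip} follow at once. The right-hand side does not change if we delete its first term and replace each $\hat a^U_{s,w}$ by $\hat a^U_{s,w}-a_w(U_v)$. These differences are bounded, and $1/\gamma\geq2$. Hence, for $s\in[(v-\tau)\vee0,v]$ and $w\in[v,r]$,
$$
|\hat a^U_{s,w}-a_w(U_v)|^{1/\gamma}\lesssim|\hat a_{s,w}(U_s)-a_w(U_s)|^{1/\gamma}+|U_s-U_v|^2.
$$
Now \eqref{CovErr} follows from \eqref{Fore}, It\^o's isometry and Jensen's inequality.
\end{proof}

\begin{lemma}\label{LeKry}
Let $\dif U_t=B_t\dif t+\sigma_t(U_t)\dif W_t$, and let $\rho\leq1$ be a stopping time with $\cK:=\mE\int_0^\rho|B_t|^2\dif t<\infty$. For every $\eps>0$ there is a constant $C_\eps$, independent of $U$ and $\rho$, such that for all Borel $g$,
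$$
\mE\int_0^\rho|g_t(U_t)|^\nu\dif t\leq(C_\eps+\eps\cK)\|g\|^\nu.
$$
\end{lemma}

\begin{proof}
Put $\bar p=p/\nu$, $\bar q=q/\nu$ and $\vartheta=\gamma(1-\frac d{2\bar p}-\frac1{\bar q})>0$. For $\iota>0$, let
$$
\cN:=\sup\Big\{\mE\int_0^\rho(P_\iota g_t)(U_t)\dif t:\ g\geq0,\ \|g\|_{\mL^{\bar q}_{\bar p}}\leq1\Big\}.
$$
This number is finite, and the supremum may be restricted to $g\in C_c(\mR^{1+d})$. Fix such a $g$ and $\lambda\geq1$, and define
$$
u(v,x):=\int_v^1{\mathrm e}^{-\lambda(r-v)}\big(\varphi_{\Sigma^U(v,r)}*P_\iota g_r\big)(x)\dif r\geq0,\qquad
G_\tau(v):=(P_{2\kappa\tau}P_\iota g_{v+\tau})(U_v).
$$
The field $u$ is adapted, Lipschitz in $v$ and smooth in $x$. For $\Sigma\in\cS_\tau$ and $n\leq2$ we have $|D^n\varphi_\Sigma|\lesssim\tau^{-n/2}\varphi_{2\kappa\tau I}$. So It\^o's formula for $u(v,U_v)$ and Lemma \ref{LeCov} give
\begin{align}\label{K1}
\begin{split}
\mE\int_0^\rho(P_\iota g_v)(U_v)\dif v\lesssim{}&\mE u(0,U_0)+\mE\int_0^\rho\big(\lambda u+|B_v||\nabla u|\big)(v,U_v)\dif v\\
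&+\mE\int_0^\rho\int_0^{1-v}{\mathrm e}^{-\lambda\tau}|e^U(v,v+\tau)|G_\tau(v)\frac{\dif\tau}\tau\dif v.
\end{split}
\end{align}
We have two bounds for $G_\tau$:
\begin{align}\label{K2}
\mE\int_0^\rho G_\tau(v)\dif v\leq\cN,\qquad G_\tau(v)\lesssim\tau^{-d/(2\bar p)}\|g_{v+\tau}\|_{L^{\bar p}}.
\end{align}
The second bound and H\"older's inequality give $\int_0^1\tau^{-\vartheta}G_\tau(v)\dif\tau\lesssim1$. Therefore $u(v,U_v)\lesssim1$, and by the Cauchy--Schwarz inequality,
$$
|\nabla u(v,U_v)|^2\lesssim\Big(\int_0^1{\mathrm e}^{-\lambda\tau}\tau^{-1/2}G_\tau(v)\dif\tau\Big)^2\lesssim\int_0^1{\mathrm e}^{-\lambda\tau}\tau^{\vartheta-1}G_\tau(v)\dif\tau.
$$
It follows that $\mE\int_0^\rho|B||\nabla u|\dif v\lesssim(\cK\lambda^{-\vartheta}\cN)^{1/2}$.

For the last term of \eqref{K1}, we use $|e^U|\leq\tau^\vartheta+\tau^{\vartheta-\vartheta/\gamma}|e^U|^{1/\gamma}$ and apply one of the bounds \eqref{K2} to each summand. By \eqref{CovErr} and $\vartheta/\gamma\leq1-d/(2\bar p)$,
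$$
\mE\int_0^{\rho\wedge(1-\tau)}|e^U(v,v+\tau)|G_\tau(v)\dif v\lesssim\tau^\vartheta(\cN+1+\cK).
$$
Altogether, $\cN\leq C\lambda+C\lambda^{-\vartheta/2}(\cN+\cK)$. Taking $\lambda$ large gives $\cN\leq C_\eps+\eps\cK$, uniformly in $\iota$. Letting $\iota\to0$, we get the same bound without $P_\iota$ for $g\in C_c$. By duality, the expected occupation measure of $(t,U_t)$ up to $\rho$ has a density in $(\mL^{\bar q}_{\bar p})^*$ with norm at most $C_\eps+\eps\cK$. It remains to integrate $|g|^\nu$ against it.
\end{proof}

\begin{definition}
An It\^o process $\dif U=B^U\dif t+\varsigma^U\dif W$ is called \emph{$K$-admissible} if $|\varsigma^U|\leq K$, $\mE\int_0^1|B^U_t|^2\dif t\leq K$, and for all Borel $g$,
\begin{align}\label{Adm}
\mE\int_0^1|g_t(U_t)|^\nu\dif t\leq K\|g\|^\nu.
\end{align}
\end{definition}

\begin{corollary}\label{CoAdm}
Let $\tilde b=b'+b''$ with $\|b'\|+\|b''\|_\infty\leq K_0$. Every solution of \eqref{SDE} with $\tilde b$ in place of $b$ is $K$-admissible, where $K$ depends only on $K_0$ and the fixed parameters.
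\end{corollary}

\begin{proof}
Let $B$ be the drift of the solution, and $\rho_n:=\inf\{t:\int_0^t|B_s|^2\dif s\geq n\}\wedge1$. Since $|b'|^2\leq1+|b'|^\nu$, Lemma \ref{LeKry} shows that $\cK_n:=\mE\int_0^{\rho_n}|B_t|^2\dif t$ satisfies
$$
\cK_n\leq C_{K_0}+3(C_\eps+\eps\cK_n)K_0^\nu.
$$
Choose $\eps$ small and let $n\to\infty$. Then apply Lemma \ref{LeKry} with $\rho=1$.
\end{proof}

Since the covariance \eqref{Sigma} is random, we need bounds that are uniform over $\cS_\tau$.

\begin{lemma}\label{LeSq}
Let $f\in C_c^\infty(\mR^{1+d})$. There is a Borel function $Q_\tau(v,x)\geq0$, $\tau\in(0,1]$, such that
\begin{align}\label{Q1}
|D^n\varphi_\Sigma*f_{v+\tau}(y)|\lesssim\tau^{-n/2}Q_\tau(v,x)
\end{align}
whenever $1\leq n\leq4$, $\Sigma\in\cS_\tau$ and $|y-x|\leq3\sqrt\tau$. Moreover,
\begin{align}\label{Q2}
\|Q_\tau\|\lesssim\tau^{\alpha/2}\|f\|_{(\alpha)},\qquad\|S\|\lesssim\|f\|,\quad\text{where }S:=\Big(\int_0^1Q_\tau^2\frac{\dif\tau}\tau\Big)^{1/2}.
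\end{align}
\end{lemma}

\begin{proof}
For $j\geq1$, let $\tau_j=2^{-j}$ and $\psi^j_r:=\sqrt{\tau_j}\,|\nabla P_{\tau_j/(2\kappa)}f_r|$. For $\tau\in(\tau_j,2\tau_j]$, define
$$
Q_\tau(v,x):=(P_{8\kappa\tau_j}\psi^j_{v+\tau})(x).
$$
Write $\Sigma=\Sigma'+\frac{\tau_j}{2\kappa}I$, so that $\frac{\tau_j}{2\kappa}I\leq\Sigma'\leq2\kappa\tau_jI$. Put one derivative on $P_{\tau_j/(2\kappa)}f_{v+\tau}$ and the others on $\varphi_{\Sigma'}$. Since
$$
|D^{n-1}\varphi_{\Sigma'}(y-z)|\lesssim\tau^{-(n-1)/2}\varphi_{8\kappa\tau_jI}(x-z),
$$
we obtain \eqref{Q1}. The first bound in \eqref{Q2} follows from Minkowski's inequality and
$\nabla P_tf(x)=\int\nabla\varphi_{tI}(z)(f(x-z)-f(x))\dif z$.

For the second bound, let $M_t$ and $M_x$ be the Hardy--Littlewood maximal operators in $t$ and in $x$. For $w\geq0$, Jensen's inequality and the symmetry of $P_t$ give
\begin{align*}
\iint S^2w\,\dif x\dif v&\leq\sum_j\iint(\psi^j_r)^2\Big(\int_{\tau_j}^{2\tau_j}P_{8\kappa\tau_j}w_{r-\tau}\frac{\dif\tau}\tau\Big)\dif x\dif r\\
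&\lesssim\iint\sum_j(\psi^j_r)^2\,M_tM_xw\,\dif x\dif r.
\end{align*}
The Littlewood--Paley inequality gives $\|(\sum_j(\psi^j_r)^2)^{1/2}\|_{L^p}\lesssim\|f_r\|_{L^p}$. By the scalar maximal inequality and the vector-valued one of Fefferman and Stein, $M_tM_x$ is bounded on $L^{r_1}(\mR;L^{r_2}(\mR^d))$ for all $r_1,r_2\in(1,\infty)$; see \cite[Chapters 5 and 6]{Gr} for these results. We take $r_1$ and $r_2$ conjugate to $q/2$ and $p/2$, and conclude by duality.
\end{proof}

\section{Proof of Theorem \ref{Th1}}

We begin with a stochastic Osgood lemma. In this section $\|\cdot\|_\mu$, $\|\cdot\|_\nu$ and $\|\cdot\|_2$ denote Lebesgue norms with respect to $\dif v\otimes\mP$.

\begin{lemma}\label{LeOs}
Let $0\leq t_0<t_1\leq1$. Let $Z$ be continuous and adapted on $[0,t_1]$, and suppose that on $[t_0,t_1]$,
$$
\Xi_t=\Xi_{t_0}+\int_{t_0}^tH_v\dif W_v+\int_{t_0}^t\Gamma_v\dif v+\Pi_t,\qquad|\Xi_t-Z_t|\leq\tfrac18Z^*_t.
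$$
Suppose also that for each integer $N\geq1$ there is a progressively measurable $\Lambda^N\geq0$ with $\|\Lambda^N\|_\mu\leq K_1$ such that, whenever $Z^*_v\leq\eps$ and $\eps\in[4^{-N},1]$,
\begin{align}\label{Os}
|H_v|^2\leq N\eps^2\Lambda^N_v,\qquad|\Gamma_v|\leq N\eps\Lambda^N_v.
\end{align}
Then for each $\delta\in(0,1)$ there is $\eta=\eta(\delta,K_1,\mu)\in(0,\delta)$ such that
$$
\mP\Big(Z^*_{t_1}>\delta,\ Z^*_{t_0}\leq\eta,\ \sup_{t\in[t_0,t_1]}|\Pi_t|\leq\eta\Big)\leq\delta.
$$
\end{lemma}

\begin{proof}
Choose $N_0$ with $2^{-N_0}\leq\delta$, and let $c=\delta/128$. Let $L$ be an integer to be chosen, put $\eta=4^{-2^LN_0}/16$, and call the event in the statement $\Omega_0$. Define
$$
T_n:=\inf\{t\geq t_0:Z^*_t\geq2^{-n}\}\wedge t_1.
$$
The intervals $[T_{2N},T_N]$ with $N\in\{N_0,2N_0,\dots,2^{L-1}N_0\}$ do not overlap. Hence $\mE(T_N-T_{2N})\leq1/L$ for one such $N$, which we fix. Let $A_t:=\int_{t_0}^t\Lambda^N_v\dif v$.

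Let $N\leq n<2N$. On $\Omega_0$ we have $|Z_{T_k}|=Z^*_{T_k}=2^{-k}$ for $k=n,n+1$. Therefore $|\Xi_{T_n}-\Xi_{T_{n+1}}|\geq\frac5{16}2^{-n}$. The increment of $\Pi$ is at most $2\eta\leq2^{-n}/16$, so on $\Omega_0$,
\begin{align}\label{Os1}
\Big|\int_{T_{n+1}}^{T_n}H_v\dif W_v+\int_{T_{n+1}}^{T_n}\Gamma_v\dif v\Big|\geq\tfrac142^{-n}.
\end{align}
Let $\rho_n:=T_n\wedge\inf\{t\geq T_{n+1}:A_t-A_{T_{n+1}}\geq c/N\}$. By \eqref{Os} with $\eps=2^{-n}$,
$$
\int_{T_{n+1}}^{\rho_n}|\Gamma_v|\dif v\leq\tfrac182^{-n},\qquad\mE\Big|\int_{T_{n+1}}^{\rho_n}H_v\dif W_v\Big|^2\leq c4^{-n}.
$$
Together with \eqref{Os1} and Chebyshev's inequality, this gives
$$
\mP\big(\Omega_0\cap\{A_{T_n}-A_{T_{n+1}}<c/N\}\big)\leq64c.
$$
Summing over the $N$ values of $n$ and using H\"older's inequality, we get
$$
c\big(\mP(\Omega_0)-64c\big)\leq\mE(A_{T_N}-A_{T_{2N}})\leq K_1L^{1/\mu-1}.
$$
Since $64c=\delta/2$, it suffices to choose $L$ so large that the right-hand side is at most $c\delta/2$.
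\end{proof}

For an admissible process $U$ and a vector field $f$, we measure the defect in the equation by
$$
\cD_f(U):=\int_0^1|B^U_t-f_t(U_t)-\beta_t(U_t)|\dif t,\qquad
\cD'(U):=\Big(\mE\int_0^1|\varsigma^U_t-\sigma_t(U_t)|^2\dif t\Big)^{1/2}.
$$
The next lemma is the main step. The point is that $\eta$ does not depend on the derivatives of $f$.

\begin{lemma}\label{LeSt}
For $K\geq1$ and $\delta\in(0,1)$ there is $\eta>0$ with the following property. For each $f\in C_c^\infty(\mR^{1+d};\mR^d)$ with $\|f\|_{(\alpha)}\leq K$, there is $C'=C'(f,K,\delta)$ such that any two $K$-admissible processes $X,Y$ with $X_0=Y_0$ satisfy
$$
\mP\big((X-Y)^*_1>\delta\big)\leq\delta+\sum_{U\in\{X,Y\}}\Big(\mP(\cD_f(U)>\eta)+C'\cD'(U)\Big).
$$
\end{lemma}

\begin{proof}
In this proof the constants in $\lesssim$ may depend on $K$, but not otherwise on $f$. Put $Z=X-Y$. In Steps 1--4 we work on an interval $[t_0,t_1]$, whose length will be bounded in terms of $K$ and the fixed parameters. We always write $\tau=r-v$.

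\smallskip
\emph{Step 1. The transformation.} For $U\in\{X,Y\}$ and $t_0\leq v\leq r\leq t_1$, let
$$
F^U(v,r,\cdot):=\varphi_{\Sigma^U(v,r)}*f_r,\qquad F^U(v,v,\cdot):=f_v.
$$
For fixed $(v,x)$, consider the ODE in $r$
$$
\partial_r\theta_r=F^U(v,r,\theta_r),\qquad\theta_v=x.
$$
Let $J_r:=\nabla_x\theta_r$ and $\Phi^U(v,x):=\theta_{t_1}$. The field $\Phi^U$ is adapted and Lipschitz in $v$. It is smooth in $x$, with derivatives bounded in terms of $f$. Since $\partial_vF^U=\frac12D^2F^U:\partial_v\Sigma^U$, variation of constants gives, for a.e. $v$, all $x$ and every symmetric matrix $A$,
\begin{align*}
\partial_v\Phi^U&=-J_{t_1}f_v(x)+\frac12\int_v^{t_1}J_{t_1}J_r^{-1}\big(D^2F^U(v,r,\theta_r):\partial_v\Sigma^U(v,r)\big)\dif r,\\
D^2\Phi^U:A&=\int_v^{t_1}J_{t_1}J_r^{-1}\big(D^2F^U(v,r,\theta_r):J_rAJ_r^{\mathsf T}\big)\dif r.
\end{align*}
From now on we take $x=U_v$ and write $\theta^U_r$ and $J^U_r$, suppressing $v$. It\^o's formula for the random field $\Phi^U$, which has no martingale part, yields
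\begin{align}\label{Ito}
\dif\Phi^U(v,U_v)=J^U_{t_1}\sigma_v(U_v)\dif W_v+\Big(J^U_{t_1}\beta_v(U_v)+\int_v^{t_1}G^U_r\dif r\Big)\dif v+\dif\Pi^U_v,
\end{align}
where
\begin{align*}
G^U_r&:=\tfrac12J^U_{t_1}(J^U_r)^{-1}\big(D^2F^U(v,r,\theta^U_r):\cE^U_r\big),\\
\cE^U_r&:=J^U_ra_v(U_v)(J^U_r)^{\mathsf T}-a_v(U_v)+e^U(v,r),
\end{align*}
and the remainder is given by $\Pi^U_{t_0}=0$ and
\begin{align*}
\dif\Pi^U_v={}&J^U_{t_1}\big(B^U_v-f_v(U_v)-\beta_v(U_v)\big)\dif v+J^U_{t_1}\big(\varsigma^U_v-\sigma_v(U_v)\big)\dif W_v\\
&+\tfrac12D^2\Phi^U(v,U_v):\big(\varsigma^U_v(\varsigma^U_v)^{\mathsf T}-a_v(U_v)\big)\dif v.
\end{align*}

\smallskip
\emph{Step 2. Uniform bounds for the flow.} Let $\ell_r:=\tau^{-d/(2p)}\|f_r\|_{L^p}$. For $\Sigma\in\cS_\tau$ and $n\leq2$ we have $\|D^n\varphi_\Sigma*f_r\|_\infty\lesssim\tau^{-n/2}\ell_r$. Interpolating linearly between $\Sigma^X$ and $\Sigma^Y$ and using \eqref{CovLip}, we also get $\|F^X-F^Y\|_\infty\lesssim\ell_rZ^*_v$. By \eqref{pq} and H\"older's inequality,
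$$
\int_v^{t_1}\tau^{-1/2}\ell_r\dif r\lesssim(t_1-t_0)^{(1-d/p-2/q)/2}.
$$
If $t_1-t_0$ is small enough, Gronwall's inequality therefore gives
\begin{align}\label{Flow}
|\theta^U_r-U_v|\leq\sqrt\tau,\qquad\|(J^U_r)^{\pm1}\|_{\rm op}\leq2,\qquad|\theta^X_r-\theta^Y_r-Z_v|\leq\tfrac18Z^*_v.
\end{align}
In particular, $\Xi_v:=\Phi^X(v,X_v)-\Phi^Y(v,Y_v)$ satisfies $|\Xi_v-Z_v|\leq\frac18Z^*_v$. By \eqref{Ito}, it has the form required in Lemma \ref{LeOs}, with $\Pi=\Pi^X-\Pi^Y$ and
\begin{align*}
H_v&=J^X_{t_1}\sigma_v(X_v)-J^Y_{t_1}\sigma_v(Y_v),\\
\Gamma_v&=J^X_{t_1}\beta_v(X_v)-J^Y_{t_1}\beta_v(Y_v)+\int_v^{t_1}(G^X_r-G^Y_r)\dif r.
\end{align*}

\smallskip
\emph{Step 3. The logarithmic estimates.} Fix $v$, and let $\eps\in[4^{-N},1]$ with $Z^*_v\leq\eps$. With the functions of Lemma \ref{LeSq}, put
\begin{gather*}
\bar Q_\tau:=Q_\tau(v,X_v)+Q_\tau(v,Y_v),\qquad\bar S:=S(v,X_v)+S(v,Y_v),\\
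\bar e_\tau:=|e^X(v,v+\tau)|+|e^Y(v,v+\tau)|.
\end{gather*}
The Cauchy--Schwarz inequality gives, for $s\in(0,1]$,
\begin{align}\label{CS}
\int_0^s\sqrt\tau\,\bar Q_\tau\frac{\dif\tau}\tau\leq\sqrt s\,\bar S,\qquad\int_{\eps^2}^1\bar Q_\tau\frac{\dif\tau}\tau\lesssim\sqrt N\,\bar S.
\end{align}
By \eqref{Q1} and \eqref{Flow}, for $n=1,2$,
\begin{align}
|D^nF^U(v,r,\theta^U_r)|&\lesssim\tau^{-n/2}\bar Q_\tau,\label{D1}\\
|D^nF^X(v,r,\theta^X_r)-D^nF^Y(v,r,\theta^Y_r)|&\lesssim\tau^{-n/2}\bar Q_\tau\Big(1\wedge\frac\eps{\sqrt\tau}\Big).\label{D2}
\end{align}
Indeed, for $\tau\leq\eps^2$, \eqref{D2} follows from \eqref{D1}. For $\tau>\eps^2$, the segment joining $\theta^X_r$ to $\theta^Y_r$ has length at most $2\eps$ and lies within distance $3\sqrt\tau$ of $X_v$. The segment joining $\Sigma^X$ to $\Sigma^Y$ lies in $\cS_\tau$ and has length $\lesssim\tau\eps$. Differentiating along these segments and using \eqref{Q1} with $n+1$ and $n+2$ derivatives gives \eqref{D2}.

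Since $\partial_rJ^U_r=\nabla F^U(v,r,\theta^U_r)J^U_r$, it follows from \eqref{Flow}--\eqref{D2} that
\begin{align}\label{JJ}
|J^U_r-I|\lesssim\sqrt\tau\,\bar S,\qquad|J^X_r-J^Y_r|\lesssim\int_0^1(\sqrt s\wedge\eps)\bar Q_s\frac{\dif s}s\lesssim\eps\sqrt N\,\bar S.
\end{align}
The second bound also holds for the inverses. Consequently,
\begin{align}\label{HH}
|H_v|+|J^X_{t_1}\beta_v(X_v)-J^Y_{t_1}\beta_v(Y_v)|\lesssim\eps(1+\sqrt N\,\bar S),
\end{align}
and by Lemma \ref{LeCov},
$$
|\cE^U_r|\lesssim1\wedge(\sqrt\tau\,\bar S+\bar e_\tau),\qquad|\cE^X_r-\cE^Y_r|\lesssim\eps(1+\sqrt N\,\bar S).
$$
For $\tau\leq\eps^2$ we estimate $G^X_r$ and $G^Y_r$ separately. For $\tau>\eps^2$ we compare their factors one at a time. This gives
$$
|G^X_r-G^Y_r|\lesssim\frac{\bar Q_\tau}\tau\times
\begin{cases}
\sqrt\tau\,\bar S+\bar e_\tau,&\tau\leq\eps^2,\\
\eps\big(1+\sqrt N\,\bar S+\tau^{-1/2}\bar e_\tau\big),&\tau>\eps^2.
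\end{cases}
$$
In both cases the coefficient of $\bar e_\tau$ is at most $\eps(\tau^{-1/2}\wedge4^N)$. By \eqref{CS},
\begin{align}\label{GG}
\int_v^{t_1}|G^X_r-G^Y_r|\dif r\lesssim\eps N(1+\bar S^2)+\eps\Theta^N_v,
\end{align}
where
$$
\Theta^N_v:=\int_0^{t_1-v}\bar Q_\tau\bar e_\tau\big(\tau^{-1/2}\wedge4^N\big)\frac{\dif\tau}\tau.
$$
Thus \eqref{HH} and \eqref{GG} give \eqref{Os} with $\Lambda^N:=C(1+\bar S^2+\Theta^N/N)$.

\smallskip
\emph{Step 4. Integrability of $\Lambda^N$.} By \eqref{Adm} and \eqref{Q2}, we have $\|\bar S\|_\nu\lesssim1$ and $\|\bar Q_\tau\|_\nu\lesssim\tau^{\alpha/2}$. By \eqref{CovErr} and $1/\gamma\geq2$, we have $\|\bar e_\tau\|_2\lesssim\tau^\gamma$. Minkowski's and H\"older's inequalities, together with \eqref{Thr}, now yield
$$
\|\Theta^N\|_\mu\lesssim\int_0^1\tau^{\alpha/2+\gamma}\big(\tau^{-1/2}\wedge4^N\big)\frac{\dif\tau}\tau\leq\int_0^1\big(1\wedge4^N\sqrt\tau\big)\frac{\dif\tau}\tau\lesssim N.
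$$
Since $\mu\leq\nu/2$, we get $\sup_N\|\Lambda^N\|_\mu\lesssim1$. So Lemma \ref{LeOs} applies on $[t_0,t_1]$, with $K_1$ independent of $f,X,Y$.

\smallskip
\emph{Step 5. Conclusion.} Divide $[0,1]$ into $n$ intervals $[s_i,s_{i+1}]$ that are short enough for Step 2. Let $\Pi^{(i)}$ be the corresponding remainders. Put $\delta_n=\delta/n$ and $\delta_i=\eta(\delta_{i+1},K_1,\mu)$ for $i=n-1,\dots,0$. Since $Z_0=0$, the event $Z^*_1>\delta$ implies that $Z^*_{s_i}\leq\delta_i$ and $Z^*_{s_{i+1}}>\delta_{i+1}$ for some $i$. By Lemma \ref{LeOs},
$$
\mP(Z^*_1>\delta)\leq\delta+\mP\Big(\max_i\sup_t|\Pi^{(i)}_t|>\delta_0\Big).
$$
By \eqref{Flow}, the first term in $\Pi^U$ is bounded by $2\cD_f(U)$. By Doob's inequality, the expected supremum of its other two terms is at most $C_{f,K}\cD'(U)$. The lemma follows with $\eta=\delta_0/8$.
\end{proof}

\begin{lemma}\label{LeCon}
Let $(X^k)_{k\geq1}$ be $K$-admissible processes with the same $K$ and with $X^k_0=\xi$. Suppose that $\cD_b(X^k)\to0$ in probability and $\cD'(X^k)\to0$. Then $X^k$ converges uniformly on $[0,1]$, in probability, to a solution of \eqref{SDE}.
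\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. Since $\mE\sup_t|X^k_t-\xi|^2\leq C_K$, there is $R$ such that $\mP((X^k)^*_1>R)\leq\delta$ for all $k$. Take $\chi\in C^\infty_c(\mR^d)$ equal to $1$ on $\{|x|\leq R\}$. Let $\eta$ be given by Lemma \ref{LeSt} for $\delta$ and $K\vee\|\chi b\|_{(\alpha)}$.

Mollification in $(t,x)$ does not increase $\|\cdot\|_{(\alpha)}$. By \eqref{Adm}, we can thus choose a mollification $f$ of $\chi b$ such that
\begin{align}\label{App}
\sup_k\mE\int_0^1|f-\chi b|(t,X^k_t)\dif t\leq\frac{\eta\delta}2.
\end{align}
Then $\limsup_k\mP(\cD_f(X^k)>\eta)\leq2\delta$. Lemma \ref{LeSt} gives
$$
\limsup_{k,l\to\infty}\mP\big((X^k-X^l)^*_1>\delta\big)\leq5\delta.
$$
Hence $X^k$ converges uniformly in probability to a continuous adapted process $X$.

Estimate \eqref{Adm} passes to $X$ for $g\in C_c$, and then for Borel $g$ by duality. In particular, $\int_0^1|b_t(X_t)|^2\dif t<\infty$ a.s. Approximating $\chi b$ by continuous functions as in \eqref{App}, we see that $\int_0^1|b_t(X^k_t)-b_t(X_t)|\dif t\to0$ in probability. The terms involving $\beta$ and $\sigma$ converge by {\bf (H)}. Therefore $X$ solves \eqref{SDE}.
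\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Let $b^k$ be mollifications of $b$ in $(t,x)$. Each $b^k$ is bounded and Lipschitz in $x$. By It\^o's theorem for random Lipschitz coefficients, the equation with drift $b^k$ has a solution $X^k$. By Corollary \ref{CoAdm}, these processes are $K$-admissible with the same $K$. We have $\cD'(X^k)=0$ and $\|(b^k-b)\1_{|x|\leq R}\|\to0$ for every $R$. By \eqref{Adm} and the tightness of $(X^k)^*_1$, it follows that $\cD_b(X^k)\to0$ in probability. Lemma \ref{LeCon} gives a solution.

If $X$ and $Y$ are two solutions, both are admissible by Corollary \ref{CoAdm}. By Lemma \ref{LeCon} the sequence $X,Y,X,Y,\dots$ converges, so $X=Y$.
\end{proof}

\section{Proof of Theorem \ref{Th2}}

Let $\upsilon:=1-\alpha-2\gamma\in(0,1)$, and put
$$
\lambda_k:=2^k,\qquad L_k:=36\lambda_k^{-\upsilon},\qquad s_k:=\sum_{j\geq k}L_j,\qquad I_k:=[s_{k+1},s_k).
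$$
Let $k_0$ be large, so that in particular $s_{k_0}\leq1$. Let $\chi_k$ be the tent function on $I_k$ which vanishes at the endpoints and equals $1$ at the midpoint. For $t\in I_k$ with $k\geq k_0$, define
$$
b_t(x):=\lambda_k^{-\alpha}\sin(\lambda_kx),\qquad m_t:=\tfrac12\lambda_k^{-2\gamma}\chi_k(t),\qquad A(t,x):=\frac1{1+m_t\cos(\lambda_kx)}.
$$
At all other times let $b=0$ and $A=1$. Then $b\in L^\infty([0,1];C^\alpha_b)$ and $2/3\leq A\leq2$. Since $L_k\geq\lambda_k^{-2}$ and $A=1$ at the endpoints of each $I_k$,
\begin{align}\label{AH}
|A(t,x)-A(s,y)|\lesssim|t-s|^\gamma+|x-y|^{2\gamma}.
\end{align}
As $A$ is bounded and continuous, the equation $\dif M_t=\sqrt{A(t,M_t)}\,\dif W_t$, $M_0=0$, has a weak solution. Set $\sigma_t:=\sqrt{A(t,M_t)}$. The required moment bounds follow from \eqref{AH} and Burkholder's inequality. A process $X=M+Y$ solves the equation of Theorem \ref{Th2} if and only if $Y_0=0$ and
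\begin{align}\label{ODE}
\dot Y_t=b_t(M_t+Y_t).
\end{align}
Away from $t=0$, this is a scalar Lipschitz ODE, so its flow is continuous and increasing. We first show that the flow doubles the distance from the origin during $I_k$.

\begin{lemma}\label{LeDou}
Let $Y^{k,\pm}$ be the solution of \eqref{ODE} on $[s_{k+1},1]$ that starts from $\pm\lambda_k^{-1}$. Then, with $C$ independent of $k$ and $k_0$,
$$
\mP\big(\pm Y^{k,\pm}_{s_k}<2\lambda_k^{-1}\big)\leq C\lambda_k^{-\upsilon}.
$$
\end{lemma}

\begin{proof}
We treat the plus sign; the other case follows by changing the signs of $z$ and $n$ below. On $I_k$ write $\lambda=\lambda_k$, $\zeta=\lambda M$ and $y=\lambda Y^{k,+}$. Let
$$
\phi(t,\zeta,y):=-\sin(\zeta+y)-\tfrac18m_t\sin(2\zeta+y).
$$
Since $\sigma_t^2(1+m_t\cos\zeta_t)=1$, we have
$$
\dot y_t=\lambda^{1-\alpha}\sin(\zeta_t+y_t)=\lambda^{1-\alpha}\sigma_t^2\,\partial^2_\zeta\phi(t,\zeta_t,y_t)+c_t\sin y_t,
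$$
where
$$
c_t:=\tfrac14\lambda^\upsilon\chi_k(t)\sigma_t^2\geq0,\qquad\int_{I_k}c_t\dif t\geq\tfrac16\lambda^\upsilon\frac{L_k}2=3.
$$
Put $n_t:=\lambda^{1-\alpha}\int_{s_{k+1}}^t\sigma_s^2\partial_\zeta^2\phi\,\dif s$. It\^o's formula for $\phi(t,\zeta_t,y_t)$ gives
$$
n_t=2\lambda^{-1-\alpha}\Big(\phi\Big|_{s_{k+1}}^t-\int_{s_{k+1}}^t(\partial_s\phi+\dot y_s\partial_y\phi)\dif s-\lambda\int_{s_{k+1}}^t\sigma_s\partial_\zeta\phi\,\dif W_s\Big).
$$
The total variation of $m$ on $I_k$ is at most $1$. Hence, by Doob's inequality,
$$
\Big\|\sup_{t\in I_k}|n_t|\Big\|_{L^2(\Omega)}\lesssim\lambda^{-1-\alpha}\big(1+\lambda^{1-\alpha}L_k+\lambda\sqrt{L_k}\big)\lesssim\lambda^{-\upsilon/2}.
$$
So $\sup_{I_k}|n|\leq0.1$ outside an event of probability at most $C\lambda^{-\upsilon}$.

When this bound holds, the process $z:=y-n$ starts from $1$ and satisfies $\dot z_t=c_t\sin(z_t+n_t)$. Since $\sin>1/2$ on $[0.8,2.6]$, we have $\dot z_t\geq c_t/2$ whenever $z_t\in[0.9,2.5]$. Thus $z$ reaches $2.5$ by time $s_k$ and does not fall below this level during $I_k$. It follows that $y_{s_k}\geq2.4$.
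\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
Choose $k_0$ so large that, with probability at least $1/2$, we have $\pm Y^{k,\pm}_{s_k}\geq2\lambda_k^{-1}=\lambda_{k-1}^{-1}$ for all $k\geq k_0$ and both signs. On this event, the monotonicity of the flow and induction give
\begin{align}\label{Sep}
\pm Y^{k,\pm}_1\geq2\lambda_{k_0}^{-1}\quad\text{for all }k\geq k_0.
\end{align}
For $t>0$, define $Y^\pm_t:=\limsup_{k\to\infty}Y^{k,\pm}_t$, and let $Y^\pm_0:=0$. These processes are adapted, and $|Y^\pm_t|\leq t$ because $|b|\leq1$. A continuous increasing map commutes with the upper limit of a bounded sequence. Applying this to the flow of \eqref{ODE} between two positive times, we see that $Y^\pm$ solve \eqref{ODE} on $(0,1]$. Hence $X^\pm:=M+Y^\pm$ are two solutions starting from $0$. By \eqref{Sep}, $\mP(X^+_1>X^-_1)\geq1/2$.
\end{proof}

\begin{remark}
If $\gamma\geq1/4$, then $M$ is a strong solution by \eqref{AH} and the Yamada--Watanabe theorem. In this case $\sigma$ and $X^\pm$ are adapted to the filtration of $W$. So, for bounded drifts, the exponent $\gamma=1/2$ is already optimal on the Wiener space.
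\end{remark}

\section{Proof of Theorem \ref{Th3}}

We use the following result \cite[Theorem 1.1]{Zh19}. Let $\xi_0$ be $\sF_0$-measurable and
$$
\xi_{j+1}=\xi_j+B_j/N+\varsigma_j(W_{(j+1)/N}-W_{j/N}),
$$
where $B_j,\varsigma_j$ are $\sF_{j/N}$-measurable, bounded by $\kappa_0$, and $\det(\varsigma_j\varsigma_j^*)\geq\kappa_1>0$. Then for $r>d+1$ and nonnegative Borel functions $g_j$,
\begin{align}\label{Disc}
\frac1N\sum_{j=1}^N\mE g_j(\xi_j)\leq C(r,d,\kappa_0,\kappa_1)\Big(\frac1N\sum_{j=1}^N\|g_j\|^r_{L^r}\Big)^{1/r}.
\end{align}

\begin{proof}[Proof of Theorem \ref{Th3}]
We verify the assumptions of Lemma \ref{LeCon}. The coefficients of \eqref{Euler} are bounded. Hence $(X^h)^*_1$ is tight and $\mE|X^h_t-X^h_s|^2\leq C|t-s|$, uniformly in $h$.

Regard $\sigma_{t_h}(X^h_{t_h})$ as a random coefficient that does not depend on $x$. It satisfies {\bf (H)} and {\bf (H$^\sigma_\gamma$)} with constants independent of $h$. Indeed, as the prediction at time $s$ we take $a_{t_h}(X^h_{t_h})$ if $t_h\leq s$, and $\hat a_{s,t_h}(X^h_s)$ otherwise. By Lemma \ref{LeKry}, the processes $X^h$ are $K$-admissible with the same $K$.

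By {\bf (H)} and the continuity in probability, for all $t$ and $R$,
$$
\sup_{|x|\leq R}\big(|\sigma_t(x)-\sigma_{t_h}(x)|+|\beta_t(x)-\beta_{t_h}(x)|\big)\to0\quad\text{in probability}.
$$
Thus $\cD'(X^h)\to0$, and the contribution of $\beta$ to $\cD_b(X^h)$ tends to zero. It remains to prove that
\begin{align}\label{Last}
\int_0^1|b_t(X^h_{t_h})-b_t(X^h_t)|\dif t\to0\quad\text{in probability}.
\end{align}
By tightness we may replace $b$ by $\chi b$, with $\chi\in C_c^\infty(\mR^d;[0,1])$. Let $f$ be a mollification of $\chi b$, and $g:=|\chi b-f|$. The sequence $\xi_j=X^h_{jh}$ has the form required for \eqref{Disc}. Apply \eqref{Disc} with $r=d+2$ and $g_j:=N\int_{jh}^{(j+1)h}g_t\dif t$ for $j<N$, $g_N:=0$. Bounding the first time step separately and using Jensen's inequality and \eqref{Adm}, we get
$$
\mE\int_0^1\big(g_t(X^h_{t_h})+g_t(X^h_t)\big)\dif t\leq2\|b\|_\infty h+C\|g\|_{L^{d+2}(\mR^{1+d})}+C\|g\|.
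$$
The last two terms can be made arbitrarily small, and \eqref{Last} is clear for the smooth function $f$. This proves \eqref{Last}.

By Lemma \ref{LeCon} and Theorem \ref{Th1}, $(X^h-X)^*_1\to0$ in probability. All moments of $(X^h-X)^*_1$ are bounded uniformly in $h$, so the convergence holds in every $L^m(\Omega)$.
\end{proof}

\end{document}
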